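\documentclass[11pt,twoside]{amsart}
\usepackage{amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\OO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\RR}{{\bf R}}
\newcommand{\EE}{{\bf E}}
\newcommand{\LL}{{\bf L}}
\newcommand{\BB}{{\bf B}}
\newcommand{\hm}{\widehat{M}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hy}{\hat{y}}
\newcommand{\hz}{\hat{z}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\liep}{\mathfrak{p}}
\newcommand{\lien}{\mathfrak{n}}
\newcommand{\lieb}{\mathfrak{b}}

\begin{document}

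\title[Lichnerowicz Conjecture for non-amenable groups]{The Lorentzian Lichnerowicz Conjecture for non-amenable conformal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed, connected semi-Riemannian manifold of dimension $n\geq 3$. The diffeomorphisms preserving the class $[g]=\{e^{2\lambda}g : \lambda\in C^\infty(M)\}$ form a Lie group $\Conf(M)$, called \emph{essential} if it fixes no metric in $[g]$. A conjecture of Lichnerowicz, now a theorem, describes the Riemannian manifolds for which this happens.

\begin{theorem}[Ferrand \cite{ferrand}, Obata \cite{obata}]
The round sphere is, up to conformal equivalence, the only closed Riemannian manifold with essential conformal group.
\end{theorem}

D'Ambra and Gromov \cite{dag} asked what survives in other signatures. Frances showed that there are many essential closed Lorentzian manifolds \cite{frances.examples}, and that in signature $(p,q)$ with $p,q\geq 2$ essential manifolds need not even be conformally flat \cite{frances.pq}. The remaining question is the following.

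\begin{quotation}
{\bf Lorentzian Lichnerowicz Conjecture (LLC).} \emph{A closed Lorentzian manifold of dimension at least $3$ with essential conformal group is conformally flat.}
\end{quotation}

We prove the conjecture, for smooth metrics and in every dimension, whenever the Lie group $\Conf(M)$ is not amenable.

\begin{theorem}\label{thm.main}
Let $(M,g)$ be a closed, connected, smooth Lorentzian manifold of dimension $n\geq 3$. If $\Conf(M)$ is essential and non-amenable, then $(M,g)$ is conformally flat.
\end{theorem}

Nothing is assumed about the identity component of $\Conf(M)$, and flatness holds on all of $M$. For instance, the LLC holds as soon as two conformal transformations generate a discrete free group of rank two. The theorem does not settle the whole conjecture: it reduces it to amenable groups, such as the group generated by one flow or one diffeomorphism, and those are not treated here.

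\subsection{Previous work on the conjecture}

One group of results concerns real-analytic metrics. Frances and Melnick \cite{fm} proved the conjecture in dimension three, when the identity component of $\Conf(M)$ is essential. Melnick and Pecastaing \cite{mp} proved it for finite fundamental group. Dumitrescu, Frances, Melnick, Pecastaing and Zeghib \cite{dfmpz} obtained a local version for vector fields, and Mehidi \cite{mehidi} treated compact quotients of conformally homogeneous spaces. In the analytic category Gromov's stratification theorem is available, and it suffices to find one conformally flat open set.

For smooth metrics, the closest results are due to Pecastaing. He proved conformal flatness when a group locally isomorphic to $\operatorname{SL}_2(\RR)$ acts essentially \cite{pec.sl2}, and when a cocompact lattice in a higher-rank simple Lie group has an unbounded conformal action \cite{pec.lattices}; see \cite{pec.solvable} for connected solvable groups. These proofs use the orbits of a connected group, or the structure theory of an ambient Lie group. Theorem \ref{thm.main} and corollary \ref{cor.structure} contain the two flatness statements just quoted.

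\subsection{Large conformal groups of closed Lorentzian manifolds}

In two situations the hypotheses of theorem \ref{thm.main} can be simplified.

\begin{corollary}\label{cor.flat}
A closed, connected, smooth Lorentzian manifold $M$ of dimension $n\geq3$ is conformally flat in each of the following cases:
\begin{enumerate}
\item $\Conf(M)$ preserves no Borel probability measure on $M$;
\item $n\leq 4$ and $\Conf(M)$ is non-amenable.
\end{enumerate}
\end{corollary}

The bound in (2) is sharp: $\OO(1,2;{\bf Z})$ acts isometrically on the product of the flat torus $\RR^{1,2}/{\bf Z}^3$ with any closed Riemannian manifold.

Large isometry groups of closed Lorentzian manifolds were described by Frances \cite{frances.coarse}. Theorem \ref{thm.main} transfers his description to conformal groups.

\begin{corollary}\label{cor.structure}
Let $M$ be a closed, connected, smooth Lorentzian manifold of dimension $n\geq3$ which is not conformally flat. Then either $\Conf(M)$ is amenable, or a finite index subgroup of it is, modulo a compact normal subgroup, isomorphic to $\operatorname{PSL}_2(\RR)$ or to a discrete subgroup of $\operatorname{PO}(1,n-1)$. In particular, every conformal action on $M$ of a locally compact group with Kazhdan's property $(T)$ has relatively compact image.
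\end{corollary}

For isometric actions of discrete groups, the last assertion is a theorem of Zimmer \cite{zimmer.lorentz}.

\subsection{Overview of proof}

We assume that $\Conf(M)$ is non-amenable and that $M$ is not conformally flat, and we construct an invariant metric. The method is to follow a random walk on $\Conf(M)$ in the Cartan bundle. It draws on Frances's holonomy sequences \cite{frances.deg}, on Zeghib's lightlike stable foliations \cite{zeghib}, and on Zimmer's amenable actions \cite{zimmer.amenable}. Lyapunov exponents were used to produce many null limit directions for isometry groups in \cite{frances.coarse}, and the idea of following a null geodesic to its projective endpoint appears in \cite{mp,dfmpz}.

Section \ref{sec.cartan} contains a curvature vanishing result, and section \ref{sec.walks} converts non-amenability into exponential decay of Jacobians. The proof then divides according to the algebraic type of the conformal curvature.

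In section \ref{sec.nil} all polynomial invariants of the curvature vanish. The random walk then contracts volume exponentially, and the curved part of $M$ is laminated by contracted lightlike hypersurfaces. The group acts amenably on the space of leaves, so some union of leaves must also lose volume exponentially. But the curvature prevents contraction transverse to the leaves. Hence this case does not occur.

In section \ref{sec.nonnil} some invariant is nonzero, and there is an invariant metric of finite volume on an open set. We show that the Oseledets stable directions are spanned, on an open set, by null conformal vector fields. A conjugate point argument shows that this set has no thin parts, and then that it is all of $M$. Averaging along the random walk gives the smooth invariant metric.

\section{Conformal curvature and vanishing conditions}\label{sec.cartan}

After passing to a double cover, we assume that $M$ is time-oriented, and we let $G$ be the group of conformal transformations preserving the time orientation. This does not affect theorem \ref{thm.main}: the group $G$ is still non-amenable, and a $G$-invariant metric can be averaged over $\Conf(M)/G$ and then descends.

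Lengths, angles and norms refer to an auxiliary Riemannian metric, and $\vol$ is the volume of $g$. We put $m=n-2$ and write $f^*g=e^{2\lambda(f,\cdot)}g$. The letter $C$ denotes constants which may change from line to line.

\subsection{The Cartan connection}

Write $\RR^{2,n}=\RR p\oplus\RR^{1,n-1}\oplus\RR p'$ and $\RR^{1,n-1}=\RR k\oplus\EE\oplus\RR k'$. Here $(p,p')$ and $(k,k')$ are orthogonal pairs of null vectors with $\langle p,p'\rangle=\langle k,k'\rangle=1$, and $\EE$ is their Euclidean orthogonal complement. Identify $\lieg=\mathfrak{o}(2,n)$ with $\wedge^2\RR^{2,n}$ by $(x\wedge y)z=\langle x,z\rangle y-\langle y,z\rangle x$.

The model space $\Ein$ is the set of null rays. Let $P$ be the group of elements of $\OO(2,n)$ which fix $o=[p]$ and preserve the time orientation of $\Ein$. For $z\in\RR^{1,n-1}$ put $\bar z=p'\wedge z$. We identify $\lieg/\liep$ with $\RR^{1,n-1}$, and embed Minkowski space in $\Ein$ by
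$$z\mapsto e^{\bar z}o=\left[\,p+z-\tfrac12\langle z,z\rangle p'\,\right].$$
Let $d(\lambda,c)\in P$ fix $\EE$ and multiply $p,p',k,k'$ by $e^{-\lambda},e^{\lambda},e^{-c},e^{c}$. On Minkowski space it multiplies $k'$, $\EE$, $k$ by $e^{\lambda+c}$, $e^\lambda$, $e^{\lambda-c}$. The elements $d(0,c)$ are the \emph{boosts}. Put $D=\{d(\lambda,c)\}\times\OO(\EE)$ and $\lien=k\wedge(\EE\oplus\RR p)$. We need three amenable subgroups of $P$:
\begin{itemize}
\item $Q$, the stabilizer of the plane $\RR p\oplus\RR k$;
\item $Q_1=D\exp(\lien)\exp(p\wedge\EE)$, the stabilizer of the line $\RR k$;
\item $Q_2=D\exp(\lien)$, which also stabilizes the plane $\RR k\oplus\RR p'$.
\end{itemize}

The conformal structure determines a principal $P$-bundle $\pi:\hm\to M$ with a normal Cartan connection $\omega$, see \cite[Sec 1.6]{cs}. We call the points of $\hm$ \emph{frames}. A frame over $x$ amounts to a conformal isomorphism $\RR^{1,n-1}\to T_xM$ together with the $1$-jet at $x$, up to a constant factor, of a metric in $[g]$. The group $G$ acts freely and properly on $\hm$, preserving $\omega$ \cite[Ch I]{kobayashi}. The curvature is a $G$-invariant, $P$-equivariant map $\kappa:\hm\to\wedge^2(\lieg/\liep)^*\otimes\liep$ whose components are the Weyl and Cotton tensors. The bracket of the $\omega$-constant fields defined by $X,Y\in\lieg$ has $\omega$-value $[X,Y]-\kappa(X,Y)$. The iterated derivatives $\kappa^{(i)}$ of $\kappa$ along these fields are again invariant and equivariant.

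Given a smooth path $a(t)$ in $\OO(2,n)$ with $a(0)=1$, let $\hx*a(t)$ be the path in $\hm$ which starts at $\hx$ and has $\omega$-velocity $a^{-1}\dot a$. Thus $\hx*e^{tX}$ is the flow of an $\omega$-constant field. This operation commutes with $G$, and
\begin{equation}\label{eq.lift}
(\hy q)*a(t)=(\hy*a'(t))\,q(t)\quad\text{if } qa(t)=a'(t)q(t),\ q(t)\in P,\ q(0)=q.
\end{equation}
So the existence of $\hx*a(t)$ depends only on the path $a(t)o$ in $\Ein$, which is then said to \emph{lift at} $\hx$. For a compact path this is an open condition on $\hx$. Sufficiently short paths lift at all frames of a given compact set. The null geodesics of $M$ are the projections of the lifts of null geodesics of $\Ein$.

\subsection{Aligned tensors}

Let $W$ be the Weyl tensor if $n\geq4$ and the Cotton tensor if $n=3$, and put $\Omega=\{W\neq0\}$. Suppose $W$ does not vanish to infinite order at $x$, and let $S_x=\nabla^iW(x)$ be its first nonzero derivative. If $f\in G$ and $D_xf=e^\lambda A$ in $g$-orthonormal frames, with $A\in\OO(1,n-1)$, then
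\begin{equation}\label{eq.tensor}
S_{f(x)}=e^{-\nu\lambda}A\cdot S_x,
\end{equation}
where $\nu=i+2$ if $n\geq4$ and $\nu=i+3$ if $n=3$. The boosts act on such tensors with eigenvalues $e^{\ell c}$, the \emph{weights} $\ell$ being integers in $[-\nu,\nu]$. A tensor is \emph{aligned} with a null line $K$ if all its weights are negative in a frame where $k$ spans $K$. This does not depend on the frame, because the unipotent elements fixing $k$ only add terms of lower weight.

\begin{lemma}\label{lem.aligned}
\begin{enumerate}
\item $|S_x|\leq C\|D_xf\|^\nu$ for all $f\in G$, with $C$ depending only on $i$.
\item $S_x$ is aligned with at most one null line.
\item If $f_j\in G$ and $D_xf_j\to0$ on $K^\perp$, for a null line $K$, then $S_x$ is aligned with $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $D_xf=r\,d(\lambda,c)\,r'$ in bounded frames, with $c\geq0$ and $r,r'$ in a compact group. Since $\nabla^iW$ is bounded on $M$, (\ref{eq.tensor}) gives $|d(0,c)r'S_x|\leq Ce^{\nu\lambda}$, which implies (1). A tensor aligned with both $\RR k$ and $\RR k'$ has only negative and only positive weights, which gives (2).

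In (3) we have $\lambda_j\to-\infty$, because $K^\perp$ contains a spacelike vector. We may assume $r'_j\to r'$. The inequality above then shows that $S_x$ is aligned with $K'=r'^{-1}\RR k$. By (1), $\lambda_j+c_j$ is bounded below. Hence $e^{-\lambda_j-c_j}D_xf_j$ tends to $0$ on $K^\perp$, while its limit points have kernel $K'^\perp$. So $K=K'$.
\end{proof}

Call $W_x$ \emph{nilpotent} if all homogeneous $\OO(1,n-1)$-invariant polynomials of positive degree vanish on it. By the Hilbert--Mumford criterion over $\RR$ \cite[Cor 4.3]{kempf}, a split one-parameter subgroup then drives $W_x$ to zero. In other words, a nilpotent $W_x$ is aligned with some null line.

\subsection{A curvature vanishing result}

Strong contraction along a line makes the curvature polynomial on it.

\begin{lemma}\label{lem.poly}
Let $\hx_j\to\hx$ and $f_j\hx_j=\hy_jq_j$, with $f_j\in G$, $\hy_j$ bounded and $q_j\in P$. Let $z\in\RR^{1,n-1}$ and $\varepsilon_j\to0$. Suppose that $\|q_j\|=O(\varepsilon_j^{-N})$ for some $N$, and that $z_j(t)=q_j(tz)$ is a polynomial path in Minkowski space of degree at most $2$, with coefficients $O(\varepsilon_j)$. Then every $\kappa^{(i)}(\hx*e^{t\bar z})$ is a polynomial in $t$ on its interval of definition.
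\end{lemma}

\begin{proof}
By (\ref{eq.lift}), with $q_j(t)=e^{-\bar z_j(t)}q_je^{t\bar z}$,
$$\kappa^{(i)}(\hx_j*e^{t\bar z})=q_j(t)^{-1}\cdot\kappa^{(i)}(\hy_j*e^{\bar z_j(t)}).$$
The operator $q_j(t)^{-1}$ is polynomial in $t$ of bounded degree, and its coefficients are $O(\varepsilon_j^{-C})$. The $l$-th derivative of the second factor is $O(\varepsilon_j^{l/2})$ on compact intervals. So a derivative of fixed, sufficiently high order of the left side tends to $0$. The left side converges smoothly to $\kappa^{(i)}(\hx*e^{t\bar z})$.
\end{proof}

For $z\neq0$, the path $t\mapsto tz$ extends to a path $[0,\infty]\to\Ein$ which is smooth in $1/t$ near $\infty$. We call it the \emph{closed ray} of $z$.

\begin{lemma}\label{lem.infinity}
If $\kappa(\hx*e^{t\bar z})$ is polynomial in $t$ and the closed ray of $z$ lifts at $\hx$, then $\kappa(\hx)=0$.
\end{lemma}

\begin{proof}
Write $e^{t\bar z}=a(t)q(t)$ with $q(t)\in P$ and $a$ smooth on $[0,\infty]$. By hypothesis $\hy(t)=\hx*a(t)$ converges as $t\to\infty$. Translations commute, so for $v,w\in\RR^{1,n-1}$
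$$\Ad(e^{t\bar z})\,\kappa_{\hx*e^{t\bar z}}(\bar v,\bar w)=\Ad(a)\,\kappa_{\hy(t)}\big(\Ad(a)^{-1}\bar v,\Ad(a)^{-1}\bar w\big).$$
Modulo $\liep$, the arguments on the right are the values at $a(t)o$ of the vector fields $\bar v$ and $\bar w$ on $\Ein$. The endpoint $[y]$ of the ray is orthogonal to $p'$, so $\bar vy$ and $\bar wy$ are both multiples of $p'$. The right side therefore tends to $0$. The left side is polynomial, so it vanishes identically.
\end{proof}

\section{Random walks and amenable actions}\label{sec.walks}

\emph{From now on $G$ is non-amenable and $\Omega\neq\emptyset$.}

Let $\mu$ be a symmetric probability measure on a countable subset of $G$. Let $\BB$ be the space of sequences $b=(b_1,b_2,\dots)$ with the product measure, and put $f^b_j=b_j\cdots b_1$.

Let $G$ act on a space with a finite quasi-invariant measure $\tau$, and let $\mathcal A$ be an invariant $\sigma$-algebra. Denote by $J_f$ the density on $\mathcal A$ of $A\mapsto\tau(fA)$ with respect to $\tau$. Call $\mathcal A$ \emph{amenable} if there is a positive, unital, $G$-equivariant linear map $C_b(G)\to L^\infty(\mathcal A)$. The next lemma is a standard argument of Kesten type.

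\begin{lemma}\label{lem.gap}
If $\mathcal A$ is amenable, there is a finite set $S\subset G$, containing $1$, with the following property. If $\mu$ charges every element of $S$, then for some $\delta>0$ and almost every $b$, we have $J_{f_j^b}=O(e^{-\delta j})$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\varpi$ be the unitary representation of $G$ on half-densities in $L^2(\mathcal A)$. If every finite subset of $G$ had almost invariant unit vectors $\xi$, a limit of the measures $|\xi|^2\tau$ would be an invariant mean on $L^\infty(\mathcal A)$. This would give an invariant mean on $C_b(G)$. So some finite set $S\ni1$ has no almost invariant vectors, and then $\|\varpi(\mu)\|<1$. The integral of $J_{f^b_j}^{1/2}$ over $b$ and $\tau$ is $\langle\varpi(\mu)^j1,1\rangle$. Hence $\sum_j(e^{\delta j}J_{f_j^b})^{1/2}$ is integrable for small $\delta$.
\end{proof}

Amenable $\sigma$-algebras arise as follows. Since $G$ acts freely and properly on $\hm$, there is an equivariant Borel map $\hm\to G$. So any invariant subset of $\hm$ with a quasi-invariant measure is amenable. Suppose an amenable group $H$ acts on this subset, commuting with $G$ and preserving null sets. Averaging over F{\o}lner sets and taking a weak-$*$ ultralimit gives a $G$-equivariant projection onto the $H$-invariant functions. So the $\sigma$-algebra of $H$-invariant sets is amenable. This applies in particular to $\hm/Q$, the bundle of null lines of $M$.

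\section{Case $W$ is everywhere nilpotent}\label{sec.nil}

We assume in this section that $W_x$ is nilpotent for all $x$, and we derive a contradiction.

For $x\in\Omega$, let $K_x$ be the null line with which $W_x$ is aligned. It depends continuously on $x$, by uniqueness. The frames in which $k$ spans $K_x$ form an invariant $Q$-reduction $\widehat\Omega$ of $\hm|_\Omega$, so $\Omega$ is amenable. We take $\mu$ finitely supported and as in lemma \ref{lem.gap}.

\subsection{Collapsing frames}

Let $\LL=\EE\oplus\RR k$, a null hyperplane of Minkowski space. In $\Ein$ it is an open subset of the light cone of $[k]$, and this cone is $Q_1$-invariant.

\begin{definition}\label{def.collapsing}
A frame $\hx$ is \emph{collapsing} if there are $f_j\in G$, bounded frames $\hy_j$, and $r_j\to1$ in $Q_1$ such that
$$f_j\hx r_j=\hy_jq_j,\qquad q_j=d_j\exp(k\wedge u_j),$$
where $d_j\in d(\lambda_j,c_j)\OO(\EE)$ and $u_j=\beta_j+\gamma_jp\in\EE\oplus\RR p$ satisfy
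$$\lambda_j\to-\infty,\qquad c_j\to+\infty,\qquad c_j=O(|\lambda_j|),\qquad |u_j|=O(e^{c_j-\lambda_j/4}).$$
\end{definition}

\begin{proposition}\label{prop.exist}
For almost every $(b,x)\in\BB\times\Omega$ and every null line $K'\neq K_x$, there is a collapsing frame $\hx\in\widehat\Omega$ over $x$ in which $k'$ spans $K'$. One can take $f_j=f_j^b$, for $j$ in an infinite set, with $r_j\in\exp(p\wedge\EE)$ and
\begin{equation}\label{eq.rates}
\lambda_j\leq C-\delta j,\qquad \lambda_j+c_j\geq-C,\qquad |u_j|\leq Cje^{c_j}
\end{equation}
for some $\delta>0$.
\end{proposition}

\begin{proof}
Choose bounded frames $\hy_j\in\widehat\Omega$ over $f_j(x)$. Then $f_j\hy_0=\hy_jh_j$, where $h_j\in Q$ and the increments $h_{j+1}h_j^{-1}$ are bounded. Let $d_j\in d(\lambda_j,c_j)\OO(\EE)$ be the projection of $h_j$ to $D$. The first inequality of (\ref{eq.rates}) is lemma \ref{lem.gap}. Let $-\ell$ be the highest weight occurring in $W_x$. By (\ref{eq.tensor}), $h_j$ multiplies the norm of this component by $e^{-\nu\lambda_j-\ell c_j}$, so $\nu\lambda_j+\ell c_j\geq-C$. Since $1\leq\ell\leq\nu$, the second inequality follows. In particular $c_j\to\infty$ and $\lambda_j-c_j\leq C-2\delta j$.

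\emph{Reduction to $Q_1$.} The quotient $Q/Q_1$ is the affine line of all lines $\RR(k+sp)$, and $h_j^{-1}$ acts on it with ratio $e^{\lambda_j-c_j}$. So $h_j^{-1}Q_1$ converges. This gives frames $\hx_j\to\hx'$ over $x$ with $f_j\hx_j=\hy_jh_j'$, where $h_j'\in Q_1$, $\|h_j'\|\leq e^{Cj}$, and $h'_j(tk)=e^{\lambda_j-c_j}tk$.

A compact segment of $\RR k$ is sent to a short path, so the whole line $\RR k$ lifts at $\hx'$. By lemmas \ref{lem.poly} and \ref{lem.infinity}, the closed rays of $\pm k$ do not. Thus the maximal null geodesic tangent to $K_x$ corresponds, in the frame $\hx'$, exactly to the line $\RR k$.

This property of $\hx'$ is invariant under $G$ and $Q_1$. If $\hy q$ has it, with $\hy$ in a compact set and $q\in Q$, then the points $q[\pm k]$ stay away from $o$, because short paths lift. So $qQ_1$ is bounded in $Q/Q_1$. We may therefore choose the bounded frames anew, with $\hy_j\in f_j\hx'Q_1$ and with $k'$ spanning $K'$ in the frame $\hy_0$. Now $h_j\in Q_1$.

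\emph{Reduction to $Q_2$.} Write $h_j=d_j\exp(k\wedge u_j)\exp(p\wedge v_j)$ with $u_j=\beta_j+\gamma_jp$ and $v_j\in\EE$. Conjugating the increment $h_{j+1}h_j^{-1}$ by $d_j$ gives
$$|v_{j+1}-v_j|\leq Ce^{\lambda_j},\quad |\beta_{j+1}-\beta_j|\leq Ce^{c_j},\quad |\gamma_{j+1}-\gamma_j|\leq Ce^{\lambda_j}(e^{c_j}+|\beta_j|).$$
So $v_j$ has a limit $v$. Moreover $|u_j|\leq Cje^{c_j}$ at each of the infinitely many times $j$ for which $c_j=\max_{i\leq j}c_i$. Take $\hx=\hy_0\exp(-p\wedge v)$ and $r_j=\exp(p\wedge(v-v_j))$.
\end{proof}

The set of collapsing frames is invariant under $G$ and $Q_2$. It is also invariant under the flows of $\bar\LL=p'\wedge\LL$.

\begin{lemma}\label{lem.propagate}
Let $\hx$ be collapsing and $z\in\LL$.
\begin{enumerate}
\item The frame $\hx*e^{t\bar z}$ is defined and collapsing for all $t\in\RR$, and each $\kappa^{(i)}(\hx*e^{t\bar z})$ is polynomial in $t$.
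\item $\kappa_{\hx}(\bar\LL,\bar\LL)\subset\lien$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $q_j$ acts on $\LL$ by
$$w+sk\ \mapsto\ e^{\lambda_j}R_jw+e^{\lambda_j-c_j}\big(s-\langle\beta_j,w\rangle+\tfrac12\gamma_j|w|^2\big)k,\qquad R_j\in\OO(\EE).$$
All coefficients are $O(e^{3\lambda_j/4})$. For $t$ in a compact interval and $j$ large, $r_j^{-1}(tz)$ is a path $z_j(t)=w_j(t)+s_j(t)k$ in $\LL$, close to $tz$. Its image under $q_j$ is short, so it lifts at $\hy_j$. Hence $\hx*e^{t\bar z}$ is defined, and (\ref{eq.lift}) gives
$$f_j(\hx*e^{t\bar z})\,r_j(t)=\big(\hy_j*e^{\overline{q_j(z_j(t))}}\big)\,d_j\exp\big(k\wedge(u_j-\gamma_jw_j(t))\big),$$
where $r_j(t)=e^{-t\bar z}r_je^{\bar z_j(t)}\to1$ in $Q_1$. So this frame is collapsing. Lemma \ref{lem.poly} completes the proof of (1).

For $X,Y\in\bar\LL$, the value $\kappa_{\hx r_j}(X,Y)$ is the image under $\Ad(q_j)^{-1}$ of an element of $\liep$ of size $O(e^{3\lambda_j/2})$. The weight decomposition of $\liep$ under boosts is $\liep_1\oplus\liep_0\oplus\lien$. The operator $\Ad(d_j)^{-1}$ is $O(e^{-c_j})$ on $\liep_1$ and $O(1)$ on $\liep_0$. Therefore $\Ad(q_j)^{-1}$ has norm $O(1+e^{-c_j}|u_j|)=O(e^{-\lambda_j/4})$ on $\liep/\lien$, and (2) follows in the limit.
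\end{proof}

\subsection{An invariant lightlike lamination}

Let $\lieb=\bar\LL\oplus\mathfrak q_2$. It is the subalgebra stabilizing the flag $\RR k\subset\RR k\oplus\RR p'$. The orbit of a collapsing frame under $Q_2$ and the flows of $\bar\LL$ is an immersed submanifold, by the orbit theorem \cite{sussmann}. On it, the distribution $\omega^{-1}(\lieb)$ is involutive by lemma \ref{lem.propagate} (2). So the orbit is an integral manifold of this distribution.

Let $\calr$ be the union of those orbits which meet $\pi^{-1}(\Omega)$, and put $V=\pi(\calr)$. These are $G$-invariant Souslin sets, hence measurable. The orbits project to lightlike hypersurfaces, which we call \emph{leaves}.

Since the $\kappa^{(i)}$ are polynomial along the flows, vanishing of $\kappa$ on an open subset of an orbit, or to infinite order at one of its points, propagates to the whole orbit. So $\kappa\neq0$ on a dense subset of each orbit in $\calr$, and $W$ does not vanish to infinite order at any point of $V$. Lifting is an open condition, so lemma \ref{lem.infinity} gives:
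\begin{equation}\label{eq.noray}
\text{no closed ray of a vector of $\LL$ lifts at a frame of $\calr$.}
\end{equation}

\begin{lemma}\label{lem.reduction}
The fibers of $\calr\to V$ are $Q_2$-orbits, and they all meet a fixed compact subset of $\hm$.
\end{lemma}

\begin{proof}
Let $\hx\in\calr$ lie over $x$, and let $K_x$ be the line spanned by $k$ in this frame. Then $D_xf_j\to0$ on $K_x^\perp$, so $K_x$ depends only on $x$ by lemma \ref{lem.aligned}. By (\ref{eq.noray}), the maximal null geodesic tangent to $K_x$ corresponds exactly to $\RR k$. As in the proof of proposition \ref{prop.exist}, this determines $\hx$ modulo $Q_1$ and shows that $\hx Q_1$ meets a fixed compact set.

It remains to consider a frame $\hy\exp(p\wedge v)\in\calr$ with $0\neq v\in\EE$. The element $\exp(p\wedge v)$ sends $-tv$ to $-tv/(1+t|v|^2/2)$. It thus sends the closed ray of $-v$ to the segment from $0$ to $-2v/|v|^2$. By (\ref{eq.noray}), this segment does not lift at $\hy$. So $\hy\notin\calr$, and $v$ is bounded when $\hy$ is bounded.
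\end{proof}

The leaves are therefore disjoint and have uniformly bounded geometry. In particular their tangent spaces $K_x^\perp$ are uniformly continuous on $V$. We can cover $\overline V$ by finitely many small balls, each lying in a chart $(t,y)\in\RR\times\RR^{n-1}$ with the following property. Every point of $V$ in the ball lies on a \emph{plaque}, that is, a piece of leaf which is a graph $t=\psi(y)$ over a fixed open disc. The plaques of a chart are bounded in $C^\infty$ and totally ordered. We \emph{label} each by the number $s=\int\psi\,dy$.

\begin{lemma}\label{lem.plaques}
\begin{enumerate}
\item The line field $K$ is $\frac12$-H\"older on $V$.
\item In each chart, $\sup|\psi_s-\psi_{s'}|\leq C|s-s'|$.
\item The Lebesgue measure of a measurable union of plaques equals the measure of its set of labels.
\item A measurable subset of $V$ is null if and only if it meets the leaf of almost every point in a null subset of that leaf.
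\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi=\psi_s-\psi_{s'}$ with $s>s'$. It is positive and bounded in $C^2$, so $|d\psi|^2\leq C\psi$ on a smaller disc. This gives (1).

The leaves lift to $\hm/Q_1$ as integral manifolds of the smooth distribution defined by $\omega^{-1}(\bar\LL\oplus\mathfrak q_1)$. The lift is a smooth function of the $2$-jet of the leaf. Indeed, the $1$-jet gives $K$, and changing the frame by $\exp(a\,p\wedge k')$ adds $a$ times the identity to the null shape operator which the distribution prescribes on $K^\perp/K$. So the third derivatives of a plaque are a fixed smooth function of its $2$-jet. Gronwall's inequality yields
$$\|\psi\|_{C^3}\leq C\,|j^2_y\psi|\quad\text{for every } y.$$
The functions $\psi/\|\psi\|_{C^3}$ thus lie in a $C^2$-compact set of nonnegative functions with nowhere vanishing $2$-jet. Each function in this set is positive almost everywhere. By compactness their integrals are bounded below, which proves (2).

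Extend $s\mapsto\psi_s$ to an interval by continuity and affine interpolation. At almost every label, $\partial_s\psi_s$ is a limit of difference quotients of plaques. So it is positive almost everywhere and has integral $1$. The change of variables formula for the Lipschitz map $(s,y)\mapsto(\psi_s(y),y)$ gives (3), and shows that this map and its inverse preserve null sets. Now (4) follows from Fubini's theorem, applied along chains of overlapping plaques.
\end{proof}

\begin{proposition}\label{prop.amenable}
The $\sigma$-algebra $\mathcal A$ of measurable unions of leaves in $(V,\vol)$ is amenable.
\end{proposition}

\begin{proof}
Give $\calr$ the product of the volume with the Haar class of $Q_2$. By lemma \ref{lem.plaques} (4), the flows of $\bar\LL$ preserve null sets. The subspace $\lieb_1=\RR\bar k\oplus\lien$ is an abelian ideal of $\lieb$. The curvature vanishes on $\wedge^2\lieb_1$, because $\lieb_1$ is one-dimensional modulo $\liep$. So the vector group $\lieb_1$ acts on $\calr$.

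By lemma \ref{lem.propagate} (2), the $\omega$-constant fields of $\lieb$ satisfy the bracket relations of $\lieb$ modulo $\lieb_1$. Let $e_1,\dots,e_m$ be a basis of $\EE$. The complete flows of $\bar e_1,\dots,\bar e_m$ then permute the $\lieb_1$-orbits, and commute on the set of these orbits. The group $D$ normalizes $\lieb_1$ and $\bar\EE$.

Average, as in section \ref{sec.walks}, first over $\lieb_1$, then over each of the $m$ flows, and then over $D$. Each step commutes with $G$ and preserves the invariance gained at earlier steps. The result is a positive, unital, equivariant map $L^\infty(\calr)\to L^\infty(\mathcal A)$.
\end{proof}

\subsection{Unions of leaves stay thick, conclusion}

Enlarge the finite support of $\mu$ so that lemma \ref{lem.gap} also applies to $\mathcal A$, and fix a generic $b$. There is then a union of leaves $A$ of positive volume such that
\begin{equation}\label{eq.small}
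\vol(f_j^bA)=O(e^{-\delta j}).
\end{equation}
Every leaf meets $\Omega$, so $A\cap\Omega$ has positive volume. Locally foliate $\Omega$ by null geodesics not tangent to $K$. By Fubini's theorem, we find $x\in A\cap\Omega$ which satisfies proposition \ref{prop.exist} and is a density point of $A$ along such a geodesic $\alpha$.

Apply proposition \ref{prop.exist} with $K'$ tangent to $\alpha$, and put $\tau_j=\lambda_j+c_j\geq-C$. The curves $\alpha_j(t)=\pi((\hx r_j)*e^{t\bar k'})$ are parametrizations of $\alpha$, and they converge smoothly. We can write
$$q_j=n_jd_j\exp(\gamma_j\,k\wedge p),\qquad n_j=\exp(k\wedge\beta_j'),\quad |\beta'_j|\leq Cj.$$
The element $n_j$ is linear, of norm $O(j^2)$, and $\langle n_jk',k\rangle=1$. The element $\exp(\gamma\,k\wedge p)$ sends $tk'$ to $tk'/(1+\gamma t)$. Its differential at $tk'$ multiplies $k'$, $\EE$, $k$ by $(1+\gamma t)^{-2}$, $(1+\gamma t)^{-1}$, $1$. Hence
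$$f_j\alpha_j(t)=\zeta_j\Big(\frac{e^{\tau_j}t}{1+\gamma_jt}\Big),\qquad\text{where } \zeta_j(t')=\pi\big(\hy_j*e^{t'\overline{n_jk'}}\big).$$

We claim that $|\gamma_j|\leq j^3e^{\tau_j}$ for large $j$. Suppose not. Take $t$ of a small fixed modulus and with the sign of $\gamma_j$. The image of the arc of $\alpha_j$ from $0$ to $t$ has length $O(1/j)$, so the frames over it are bounded. By (\ref{eq.lift}) and (\ref{eq.rates}),
$$\|D_{\alpha_j(t)}f_j\|\leq Cj^2\big(e^{\tau_j}\gamma_j^{-2}+e^{\lambda_j}\big)\longrightarrow0.$$
Since $\alpha_j(t)$ stays in a compact subset of $\Omega$, this contradicts lemma \ref{lem.aligned} (1).

By the claim, on the interval $|t|\leq j^{-10}e^{-\tau_j}$ the change of parameter $t\mapsto t'$ has derivative $(1+o(1))e^{\tau_j}$. This interval shrinks to the density point $x$. So the set
$$I_j=\{t' : |t'|\leq 2j^{-10},\ \zeta_j(t')\in f_jA\}$$
has measure at least $j^{-10}$ for large $j$.

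For $|t'|\leq2j^{-10}$, the curve $\zeta_j$ has velocity $O(j^2)$, acceleration $O(j^4)$, and diameter $O(j^{-8})$. By lemma \ref{lem.plaques} (1), the slopes along it of the plaques that it meets differ from the slope of $K^\perp_{f_j(x)}$ by $O(j^{-4})$. The component of $\dot\zeta_j(0)$ transverse to $K^\perp_{f_j(x)}$ is bounded below, because $\langle n_jk',k\rangle=1$. It follows that the height of $\zeta_j$ above any of these plaques has derivative bounded away from $0$.

By lemma \ref{lem.plaques} (2), the labels $s_1,s_2$ of the plaques through $\zeta_j(t_1')$ and $\zeta_j(t'_2)$ satisfy $|t_1'-t_2'|\leq C|s_1-s_2|$, for all $t_1',t_2'\in I_j$. These plaques lie in $f_jA$. Lemma \ref{lem.plaques} (3) now gives $\vol(f_jA)\geq j^{-10}/C$ for infinitely many $j$, which contradicts (\ref{eq.small}).

\section{Case $W$ is somewhere not nilpotent}\label{sec.nonnil}

By section \ref{sec.nil}, there is a homogeneous invariant polynomial $I$ of degree $l>0$ such that $\Omega_0=\{I(W)\neq0\}$ is nonempty. By (\ref{eq.tensor}), the metric $g_0=|I(W)|^{2/\nu l}g$ on $\Omega_0$ is $G$-invariant. It has finite volume.

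\subsection{Stable null directions}

Let $\Gamma$ be a countable dense subgroup of $G$ containing the set $S$ given by lemma \ref{lem.gap} for $\hm/Q$. Take $\mu$ symmetric, charging every element of $\Gamma$, and with $\log\sup_M\|Df\|$ integrable.

Let $Y\supset\Omega_0$ be the largest subset of $M$, modulo null sets, which carries a finite $\Gamma$-invariant measure $\phi^n\vol$ with $\phi>0$. We choose $\phi^2g=g_0$ on $\Omega_0$. Writing $fb$ for the sequence $(f,b_1,b_2,\dots)$, consider the invertible, measure-preserving map
$$T(b,b',x)=\big((b_2,b_3,\dots),\ b_1^{-1}b',\ b_1(x)\big)$$
of $\BB^2\times Y$. Its positive iterates act on $Y$ by $f_j^b$, and its negative iterates by $f_j^{b'}$. By the random ergodic theorem \cite{kakutani}, $T$-invariant functions depend only on $x$ and are $\Gamma$-invariant.

For almost every $(b,z)\in\BB\times M$, the set $\{j:\lambda(f_j^b,z)\geq-R\}$ has
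\begin{equation}\label{eq.Y}
\begin{cases}\text{density tending to $1$ as $R\to\infty$}&\text{if } z\in Y,\\
\text{lower density $0$ for every $R$}&\text{if } z\notin Y.\end{cases}
\end{equation}
The first line is Birkhoff's theorem, as $e^{\lambda(f,z)}=\phi(z)/\phi(fz)$. For the second, note that $L^2(M\setminus Y)$ has no invariant half-density. So $\varpi(\mu)^j\to0$ strongly on it, and the integral of $e^{n\lambda(f_j^b,z)/2}$ over $\BB\times(M\setminus Y)$ tends to $0$. Apply Fatou's lemma to the Ces\`aro means.

On $Y$ the exponent of $\lambda$ is zero, so the Lyapunov exponents of $D_xf_j^b$ are $\chi,0,\dots,0,-\chi$. The Jacobian of $f$ on $\hm/Q$, at a point over $x$, is at least $e^{n\lambda}\|e^{-\lambda}D_xf\|^{-m}/C$. Lemma \ref{lem.gap} therefore gives $\chi>0$ almost everywhere. Let $K_b(x)$ be the Oseledets line of exponent $-\chi$. It is null, and $f_*K_b=K_{f^{-1}b}$ for $f\in\Gamma$. The lines $K_b(x)$ and $K_{b'}(x)$ are the stable and unstable lines of $T$, so they are almost surely distinct.

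\begin{definition}
Let $U_b$ be the largest open set which lies in $Y$ up to a null set, and on which $K_b$ agrees almost everywhere with a smooth line field. On $U_b$, we denote this smooth field by $K_b$.
\end{definition}

\subsection{Smoothness of the stable directions}

We first give a way of producing points of $U_b$. Suppose that to each $\xi=(b,b',x)$ in a $T$-invariant set we have assigned, measurably and equivariantly, a $1$-jet at $x$ of a metric in $[g]$, up to a constant factor. A frame is \emph{adapted} to $\xi$ if it has this $1$-jet, and $k,k'$ span $K_b(x),K_{b'}(x)$. The adapted frames form a $D$-orbit. Choose measurably an adapted frame $\hy(\xi)$ which is isometric for $\phi^2g$. Then
\begin{equation}\label{eq.cocycle}
f_j^b\,\hy(\xi)=\hy(T^j\xi)\,d_j,\qquad d_j\in d(0,c_j)\OO(\EE),
\end{equation}
and $c_j/j\to\chi$ along any sequence of times at which $\hy(T^j\xi)$ is bounded.

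\begin{lemma}\label{lem.sweep}
For almost every $(b,b')$, there is a conull set of points $x$ in the domain of the assignment, called \emph{generic}, with the following property. Let $\hx(t)$ be a smooth curve of frames which is adapted to a generic point for almost every $t$. Suppose that
$$(t,w,s)\mapsto\pi\big(\hx(t)*e^{\bar w}*e^{s\bar k}\big),\qquad w\in\EE,\quad |t|,|w|,|s|<\rho,$$
is a diffeomorphism onto an open set. Then this set lies in $U_b$.
\end{lemma}

\begin{proof}
For rational $\rho'$, consider the set of $\xi$ for which $\hy(\xi)*e^{\bar w}$ is defined whenever $|w|\leq\rho'$. It is $T$-invariant by (\ref{eq.cocycle}). By Birkhoff's theorem, for almost every $\xi$ in this set, the frames $\hy(T^j\xi)*e^{\bar w}$ with $|w|\leq\rho'$ lie in a fixed compact set for a set of times $j$ of density greater than $\frac12$. If $\hz=\hy(\xi)*e^{\bar w}*e^{s\bar k}$, then
$$f_j^b\hz=\big(\hy(T^j\xi)*e^{\overline{R_jw}}*e^{se^{-c_j}\bar k}\big)\,d_j,\qquad R_j\in\OO(\EE).$$
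Along these times, $\lambda(f_j^b,\pi\hz)$ is bounded and the direction $k$ of $\hz$ is contracted exponentially. Replacing $\hy(\xi)$ by another adapted frame only changes $w$ and $s$ by similarities.

These conclusions thus hold at almost every point $z$ of the open set in the statement. By (\ref{eq.Y}) almost every such $z$ lies in $Y$, and by Oseledets' theorem $K_b(z)$ is the direction $k$ of $\hx(t)*e^{\bar w}*e^{s\bar k}$. This direction depends smoothly on $z$.
\end{proof}

If the projection of $\hx(t)$ has nonzero velocity in the direction $k'$, the map in lemma \ref{lem.sweep} is a diffeomorphism for small $\rho$.

\begin{proposition}\label{prop.smooth}
For almost every $b$, the set $U_b$ contains almost every point of $\Omega_0$.
\end{proposition}

\begin{proof}
We use the $1$-jet of $g_0$ to define adapted frames, and $\exp$ is the exponential map of $g_0$.

\emph{Step 1: $K_b$ is Lipschitz on each of countably many sets which cover almost all of $\Omega_0$.} This is the non-crossing argument familiar from geodesic foliations, compare \cite{zeghib}. For almost every $x$, let $H_x$ be the image under $\exp_x$ of a small ball in $K_b(x)^\perp$. Repeat the proof of lemma \ref{lem.sweep}, with $\exp_x(w+sk)$ in place of $\hz$. For $z\in H_x$, it gives a set of times of density greater than $\frac12$ along which $\lambda(f_j^b,z)$ is bounded, $D_zf_j^b$ is bounded on $T_zH_x$, and some vector is contracted to $0$. In particular $\|D_zf_j^b\|\to\infty$ along these times.

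Two such sets of times have infinite intersection, so two hypersurfaces $H_x$ and $H_{x'}$ never meet transversally. The hypersurface $\exp_x(K^\perp)$ depends smoothly on $(x,K)$. So if the radii are bounded below, and $x,x'$ are nearby points in a compact subset of $\Omega_0$, then $H_x$ and $H_{x'}$ meet transversally as soon as the angle between $K_b(x)$ and $K_b(x')$ exceeds a large multiple of $d(x,x')$. This proves step 1.

\emph{Step 2: differentiability along unstable geodesics.} Let $\alpha_\xi(t)=\exp_x(tk')$, where $k'$ is read in the frame $\hy(\xi)$. By (\ref{eq.cocycle}) for negative times, the tangent vectors of $\alpha_\xi$ are contracted exponentially by a subsequence of $f_j^{b'}$. So $\alpha_\xi$ is tangent to $K_{b'}$ at each of its Oseledets-regular points.

Apply step 1 to $b'$. On each of the resulting sets, the maps which move $x$ a small distance along the geodesic tangent to $K_{b'}(x)$ are uniformly bi-Lipschitz and tend to the identity. Fubini's theorem then has two consequences. A null set meets a short arc of $\alpha_\xi$ in a null set, for almost every $\xi$. A set of positive volume meets such arcs in positive length, for a set of $x$ of positive volume.

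Transport the frame $\hy(\xi)$ along $\alpha_\xi$ by the connection of $g_0$. For almost every small $t$, the line $K_b(\alpha_\xi(t))$ is spanned by
$$k+\eta_\xi(t)-\tfrac12|\eta_\xi(t)|^2k',\qquad \eta_\xi(t)\in\EE.$$
By step 1 and the first consequence, $\eta_\xi$ is approximately differentiable almost everywhere near $0$. By the second, it is approximately differentiable at $0$ itself, for almost every $\xi$. That is, $\varepsilon^{-1}\eta_\xi(\varepsilon t)$ converges in measure to a linear function of $t$ as $\varepsilon\to0$.

\emph{Step 3: zooming in.} Since $f_j^{b'}$ is an isometry of $g_0$,
$$\eta_\xi(t)=e^{c'_j}R'_j\,\eta_{T^{-j}\xi}(e^{-c'_j}t),\qquad R_j'\in\OO(\EE),$$
where $e^{-c'_j}$ is the contraction of $k'$. By Egorov's theorem and Poincar\'e recurrence, $T^{-j}\xi$ returns infinitely often to a set on which the frames are bounded and the convergence in step 2 is uniform. Along these times $c_j'\to\infty$. So $\eta_\xi$ is a limit in measure of linear functions, and it agrees almost everywhere near $0$ with a linear function.

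This provides a smooth curve of frames over $\alpha_\xi$ which is adapted to a generic point for almost every $t$. Lemma \ref{lem.sweep} shows that $x\in U_b$.
\end{proof}

The condition $x\in U_b$ is $T$-invariant. So there is a $\Gamma$-invariant set $Y'$ of positive volume such that $U_b=Y'$ modulo a null set, for almost every $b$.

\subsection{Null conformal vector fields}

\begin{proposition}\label{prop.killing}
For almost every $b$, the distribution $K_b^\perp$ is integrable on $U_b$, and $K_b$ is locally spanned by a future-directed conformal vector field $Z_b$, unique up to a positive constant. At almost every point of $Y'$, the tensor $W$ is invariant under $\SO^0(E)$ for some $3$-dimensional Lorentzian subspace $E$.
\end{proposition}

\begin{proof}
By (\ref{eq.cocycle}) and Poincar\'e recurrence, a tensor at $x$ which depends measurably and equivariantly on $(b,b',x)$ is invariant under the boosts fixing $K_b(x)$ and $K_{b'}(x)$.

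Let $Z$ span $K=K_b$ locally, and consider the form $g(\nabla_XZ,X')$ for $X\in K^\perp$ and $X'\in K^\perp/K$. Modulo multiples of $g$, it defines a conformally invariant tensor, linear in $Z$, none of whose weights is zero. This tensor must vanish. So $K^\perp$ is integrable, and
$$L_Zg=2\psi g+Z^\flat\otimes\theta+\theta\otimes Z^\flat$$
for a unique function $\psi$ and a unique $1$-form $\theta$. The form $\theta$ does not depend on the metric in $[g]$, and replacing $Z$ by $e^hZ$ adds $dh$ to it. So $F=d\theta$ depends only on $K$, and we must show that $F=0$.

For almost every $x\in U_b$ we can find $b',b''$ such that $K_b,K_{b'},K_{b''}$ are distinct at $x$, and $F_x,W_x$ are invariant under the boosts of both pairs $(K_b,K_{b'})$ and $(K_b,K_{b''})$. Let $E$ be the span of the three lines. These boosts generate a Borel subgroup of $\SO^0(E)$, so $F_x$ and $W_x$ are invariant under all of $\SO^0(E)$. Hence $E$ lies in the kernel of $F_x$. If $n\geq4$, then moreover $W_x(X,X',\cdot,\cdot)$ vanishes on $E$ for all $X,X'\in E^\perp$.

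Choose $Z$ with $Z^\flat$ closed. Then $\nabla_XZ=\psi X+\frac12\theta(X)Z$ for $X\in K^\perp$. Differentiating along the leaves of $K^\perp$ shows that $R(X,X')Z$ equals $\frac12F(X,X')Z$ plus a combination of $X$ and $X'$. Pair this with $Z'\in K_{b'}(x)$, for $X,X'\in E^\perp$. The Schouten terms drop out, and
$$\tfrac12F(X,X')\,g(Z,Z')=W(X,X',Z,Z')=0.$$
So $F$ vanishes almost everywhere on $U_b$, hence everywhere.
\end{proof}

Let $V_{bb'}$ be the open set of points of $U_b\cap U_{b'}$ where $K_b\neq K_{b'}$. It equals $Y'$ modulo a null set. The locally defined metric
$$g_{bb'}=g/|g(Z_b,Z_{b'})|$$
is unique up to a constant. From now on we use its $1$-jet to define adapted frames.

\begin{lemma}\label{lem.geodesic}
For almost every $\xi\in\BB^2\times Y'$, the maximal null geodesic tangent to $K_b(x)$ lies in $V_{bb'}$, and is an integral curve of $K_b$. The same holds for $K_{b'}(x)$.
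\end{lemma}

\begin{proof}
There are infinitely many $j$ such that $\hy(T^j\xi)$ lies in a fixed compact set and $f_j^bV_{bb'}$ contains a ball of fixed radius about $f_j^b(x)$. By (\ref{eq.cocycle}), the line $\RR k$ lifts at $\hy(\xi)$, and its projection lies in $V_{bb'}$. It is an integral curve, because $K_b$ is geodesic. It remains to show that the closed rays of $\pm k$ do not lift.

The set of $\xi$ for which the closed ray of $k$ lifts is $T$-invariant. On it, put $\hz(\xi)=\hy(\xi)*e^{(\pi/2)X}$, where $X=\bar k+p\wedge k'$. The rotation $a=e^{(\pi/2)X}$ sends $p$ to $k$ and $k$ to $-p$, so $a^{-1}d(0,c)a=d(c,0)$. Boosts preserve the closed ray, so (\ref{eq.lift}) gives
$$f_j^{b'}\hz(\xi)\in\hz(T^{-j}\xi)\,d(-c_j',0)\OO(\EE).$$
For almost every such $\xi$, there is a set of times of positive density along which $\hz(T^{-j}\xi)$ is bounded and $c'_j\to\infty$. Since $d(-c_j',0)$ is a contracting homothety, $\lambda(f_j^{b'},\cdot)\to-\infty$ along these times, uniformly on a neighborhood of $\pi\hz(\xi)$. This neighborhood meets $V_{bb'}$, contradicting (\ref{eq.Y}). The ray of $-k$ is treated in the same way, and the roles of $b$ and $b'$ are symmetric.
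\end{proof}

\subsection{Uniform estimates}

The statements of this subsection hold for almost every $(b,b')$, with constants independent of $(b,b')$. Write $\|Z\|_x$ for the norm of the $2$-jet at $x$ of a conformal vector field. This jet satisfies a linear differential equation with bounded coefficients along every path of bounded speed.

\begin{lemma}\label{lem.extension}
For each $R$ there is $\varepsilon>0$ such that $V_{bb'}$ contains the ball $B(x,\varepsilon)$ whenever $x\in V_{bb'}$ and $\|Z_b\|_x\|Z_{b'}\|_x\leq R\,|g_x(Z_b,Z_{b'})|$.
\end{lemma}

\begin{proof}
It is enough to treat almost every $x$. By lemma \ref{lem.geodesic} and Fubini's theorem, we may assume that the null geodesic tangent to $K_{b'}(x)$ lies in $V_{bb'}$, and that almost all of its points are generic. Along it, adapted frames are built from the $1$-jets of $Z_b$ and $Z_{b'}$. By the differential equation for the jets, they form a curve of frames with uniform $C^2$ bounds on a uniform interval, depending only on $R$. Lemma \ref{lem.sweep} gives a uniform ball about $x$ in $U_b$, and symmetrically in $U_{b'}$. The same differential equation keeps $g(Z_b,Z_{b'})$ nonzero on a smaller uniform ball.
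\end{proof}

Consequently, if a smooth path leaves $V_{bb'}$, then $g(Z_b,Z_{b'})$, continued along the path, tends to $0$ at the first exit point. Fix $\varepsilon_0$ so that null geodesic arcs of length at most $2\varepsilon_0$ have no conjugate points.

\begin{lemma}\label{lem.jacobi}
Let $Z,Z'$ be null conformal vector fields along an open null geodesic arc $\alpha$ of length at most $2\varepsilon_0$. Suppose that $Z,Z',\dot\alpha$ are pairwise independent at one point. Then $g(Z,Z')$ does not tend to $0$ at both ends of $\alpha$.
\end{lemma}

\begin{proof}
The numbers $a=g(Z,\dot\alpha)$ and $a'=g(Z',\dot\alpha)$ are nonzero constants. The conformal field $J=a'Z-aZ'$ is orthogonal to $\dot\alpha$. Its flow preserves null geodesics, so it defines a Jacobi field in the Euclidean bundle $\dot\alpha^\perp/\dot\alpha$. This Jacobi field has squared norm $-2aa'g(Z,Z')$. It is nonzero, so it cannot vanish at both ends.
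\end{proof}

Thus a null geodesic through a point of $V_{bb'}$, tangent to neither $K_b$ nor $K_{b'}$, remains in $V_{bb'}$ for a length $\varepsilon_0$ on at least one side.

\begin{proposition}\label{prop.harnack}
On $U_b$ we have $\|Z_b\|_x\leq C|Z_b(x)|$.
\end{proposition}

\begin{proof}
Write $Z=Z_b$ and $L_Zg=2\psi g$. We first show that
\begin{equation}\label{eq.div}
|\psi|\leq C|Z|.
\end{equation}
Along an affinely parametrized geodesic $\alpha$ given by lemma \ref{lem.geodesic}, with $|\dot\alpha(0)|=1$, write $Z=y^2\dot\alpha$ with $y>0$. From $\nabla_ZZ=2\psi Z$ we get $\psi=y\dot y$. Also $\nabla_XZ\equiv\psi X$ modulo $K_b$, for $X\in K_b^\perp$. So the Jacobi fields in $\dot\alpha^\perp/\dot\alpha$ obtained by pushing a vector with the flow of $Z$ are $y$ times parallel fields. Hence $|\ddot y|\leq Cy$ on a uniform interval about $0$. As $y$ is positive there, $|\dot y(0)|\leq Cy(0)$. This proves (\ref{eq.div}) almost everywhere, hence on all of $U_b$.

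Now let $x\in V_{bb'}$ and normalize $|Z(x)|=1$. Let $\alpha$ be a null geodesic from $x$, not tangent to $K_{b'}$, with bounded velocity and $g(Z,\dot\alpha)=1$. It stays in $V_{bb'}$ for a uniform time on one side. Let $Z_0$ be the parallel extension of $Z(x)$. As $Z$ is null,
$$Z=Z_0+J-\tfrac12|J|^2\dot\alpha,\qquad J\perp Z_0,\dot\alpha,\quad J(0)=0,$$
where $|J|^2=g(J,J)$. A conformal field satisfies $\ddot Z=R(\dot\alpha,Z)\dot\alpha+2\dot\psi\,\dot\alpha$ along a null geodesic. Taking components,
$$\ddot J=O(1+|J|),\qquad \frac{d}{dt}\big(2\psi+g(J,\dot J)\big)=O(1+|J|).$$
Put $L=|\dot J(0)|$, and suppose $L\geq1$. For small $t$, the first equation gives $|J|\leq2|t|L$ and $|g(J,\dot J)|\geq|t|L^2/2$. By (\ref{eq.div}), $|\psi|\leq C(1+|J|^2)$. The second equation then gives
$$|t|L^2/2\leq C(1+L+t^2L^2).$$
Fixing a sufficiently small $t$, on the side where $\alpha$ stays in $V_{bb'}$, we obtain a bound on $L$. This bounds $\nabla_{\dot\alpha}Z$ at $x$, and also $2\dot\psi(0)=-L^2+O(1)$. The admissible vectors $\dot\alpha(0)$ span $T_xM$ uniformly, so $\nabla Z$ and $d\psi$ are bounded at $x$. Together with $Z(x)$, they determine the $2$-jet. Finally, $V_{bb'}$ is dense in $U_b$.
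\end{proof}

In particular, the radius in lemma \ref{lem.extension} depends only on a lower bound for the angle between $K_b(x)$ and $K_{b'}(x)$.

\subsection{Global transverse foliations on $M$}

On a connected open subset of $U_b$, the monodromy of $Z_b$ is a character of the fundamental group with values in $\RR_{>0}$.

\begin{proposition}\label{prop.global}
There is a symmetric set $\mathcal G\subset\BB^2$ of positive measure such that, for $(b,b')\in\mathcal G$:
\begin{enumerate}
\item $V_{bb'}=M$, and the angle between $K_b$ and $K_{b'}$ is bounded below independently of $(b,b')$;
\item for large $j$, the expansion of $Df_j^b$ on $K_b$ is everywhere smaller than its expansion on $K_{b'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N=\dim\lieg+1$ independent random sequences $b^1,\dots,b^N$. Let $U$ be the set of points of $\bigcap_iU_{b^i}$ where the lines $K_{b^i}$ are not all equal. It is open and nonempty. If two of the lines make a definite angle at $x\in U$, then each of the $N$ lines makes a definite angle with one of those two. By lemma \ref{lem.extension} and proposition \ref{prop.harnack}, $U$ then contains a ball of definite radius about $x$. So all the angles tend to $0$ at the boundary of $U$.

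By lemma \ref{lem.jacobi}, almost every null geodesic through any given point of $U$ remains in $U$ for a length $\varepsilon_0$ on at least one side. Starting from $x\in U$, take two successive null geodesic steps, choosing each direction and each signed length in $[-\varepsilon_0,\varepsilon_0]$ uniformly at random. With probability at least $\frac14$ the path stays in $U$. The endpoint map is a submersion almost everywhere and depends smoothly on $x\in M$. So the laws of the endpoints are uniformly absolutely continuous. It follows that the balls of radius $2\varepsilon_0$ for the path metric of $U$ have volume bounded below. Hence \emph{each component of $U$ has path diameter at most $C$}.

Fix a component $U_0$. The conformal vector fields on its universal cover form a space of dimension at most $\dim\lieg$, and the $Z_{b^i}$ are eigenvectors of $\pi_1(U_0)$. Eigenvectors with distinct characters are independent. So two of them, say $Z_b$ and $Z_{b'}$, have the same monodromy. For $f\in\Gamma$, the function
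$$\rho_f=\log\frac{|Df(Z_b)|}{|Df(Z_{b'})|}$$
is then well defined on $U_0$.

The set $fU_0$ is a component of the open set associated with the sequences $f^{-1}b^i$. Their joint law is absolutely continuous with respect to that of the $b^i$, so the diameter bound and proposition \ref{prop.harnack} apply to them. Thus $\rho_f\circ f^{-1}$ has bounded gradient on a domain of bounded path diameter. The oscillation of $\rho_f$ is therefore at most $C$, for every $f\in\Gamma$.

Now $\rho_f-\rho_1$ is the logarithm of the ratio of the expansions of $Df$ on $K_b$ and on $K_{b'}$. For $f=f_j^b$ it tends to $-\infty$ almost everywhere. By the oscillation bound, it does so uniformly on $U_0$. Fix $f$ with $\rho_f-\rho_1\leq-1$. Since $Df$ is uniformly continuous on the unit tangent bundle, the angle between $K_b$ and $K_{b'}$ is bounded below on $U_0$. So $U_0$ has empty boundary, and $U_0=M$. The same argument applies with $b$ and $b'$ exchanged.

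Almost every $N$-tuple contains such a pair, so these pairs have positive measure. We obtain $\mathcal G$ by fixing a small enough lower bound for the angle.
\end{proof}

\subsection{The invariant metric, conclusion}

Fix a generic pair $(b,b')\in\mathcal G$. Put $f_j=f_j^b$, $\lambda_j=\lambda(f_j,\cdot)$ and $\sigma_j=e^{-\lambda_j}=(\phi\circ f_j)/\phi$. Call $j$ \emph{good} if $T^j$ sends the pair $(b,b')$ into $\mathcal G$. Since $Y$ now has full measure in $M$, Birkhoff's theorem shows that
$$\sigma=\lim_{N\to\infty}\frac1N\sum_{j<N,\ j\text{ good}}\sigma_j$$
exists almost everywhere in $(0,\infty]$. The function $\phi\sigma$ is the conditional expectation of $1_{\mathcal G}\,\phi$ on the $T$-invariant sets. It is therefore $\Gamma$-invariant and independent of $(b,b')$. It is finite on $\Omega_0$, where $\phi$ is bounded.

\emph{The function $\sigma$ is continuous and positive.} The closed form $\vartheta=\frac12d\log|g(Z_b,Z_{b'})|$ is globally defined. Let $\vartheta_j$ be the corresponding form for the image of the pair under $T^j$. Then
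\begin{equation}\label{eq.dlambda}
d\lambda_j=f_j^*\vartheta_j-\vartheta.
\end{equation}
By proposition \ref{prop.harnack} and the differential equation for the jets, the forms $\vartheta_j$ with $j$ good are bounded in $C^\infty$.

For good $j$, the map $Df_j$ sends the splitting $K_b\oplus(K_b\oplus K_{b'})^\perp\oplus K_{b'}$ to another splitting with angles bounded below. Up to bounded factors, it expands the middle summand by $e^{\lambda_j}$, and the product of its expansions on the two lines is $e^{2\lambda_j}$. Proposition \ref{prop.global} (2) gives
\begin{equation}\label{eq.leafnorm}
\|Df_j|_{K_b^\perp}\|\leq Ce^{\lambda_j}.
\end{equation}
By (\ref{eq.dlambda}), $|d\sigma_j|\leq C(1+\sigma_j)$ along $K_b^\perp$. In the limit, the bounded function $h=1/(1+\sigma)$ satisfies $|dh|\leq Ch$ weakly along $K_b^\perp$. Exchanging $b$ and $b'$ gives the same along $K_{b'}^\perp$. These two smooth distributions span $TM$, so $h$ is Lipschitz with $|dh|\leq Ch$. It is nonzero on $\Omega_0$, hence everywhere. So $\sigma$ is a Lipschitz function on $M$.

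We have $\int_M\sigma_j^{-n}\,d\!\vol=\vol(M)$ for all $j$. By Jensen's inequality and Fatou's lemma, $\sigma^{-n}$ is integrable. A Lipschitz function on an $n$-manifold with this property has no zero. So $\sigma^{-2}g$ is a continuous $\Gamma$-invariant metric. In particular, the $\lambda_j$ are uniformly bounded.

\emph{The function $\sigma$ is smooth.} Differentiating $g(Z_b,Z_b)=0$ along $Z_{b'}$ gives $g(Z_b,[Z_b,Z_{b'}])=0$. Hence $Z_b$ is a Killing field of $g_{bb'}$, and the leaves of $K_b^\perp$ are totally geodesic for this metric. For good $j$, the map $f_j$ sends the Levi-Civita connection of $g_{bb'}$ to a connection in a $C^\infty$-bounded family. In exponential coordinates, its restriction to a leaf is linear, with bounded norm by (\ref{eq.leafnorm}). So all leafwise derivatives of $f_j$ are bounded uniformly in good $j$. By (\ref{eq.dlambda}), the same holds for $\sigma_j$.

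Thus $\sigma$ has bounded derivatives of all orders along the leaves of $K_b^\perp$, and symmetrically along those of $K_{b'}^\perp$. In coordinates which straighten both foliations, all the pure derivatives $\partial_i^l\sigma$ are bounded. Ellipticity of $\sum_i\partial_i^{2l}$ shows that $\sigma$ is smooth.

The smooth metric $\sigma^{-2}g$ is invariant under the dense subgroup $\Gamma$, hence under $G$. This proves theorem \ref{thm.main}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of corollary \ref{cor.flat}]
An amenable or inessential group preserves a probability measure on $M$, so (1) follows from theorem \ref{thm.main}.

For (2), suppose that $M$ is not conformally flat. By section \ref{sec.nil} and proposition \ref{prop.killing}, there is a point of $\Omega_0$ where the nonzero tensor $W$ is invariant under $\SO^0(1,2)$. As a representation of this group, the space of Cotton tensors for $n=3$ is irreducible of dimension $5$, and the space of Weyl tensors for $n=4$ is the sum of two copies of it. Neither has a nonzero fixed vector.
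\end{proof}

\begin{proof}[Proof of corollary \ref{cor.structure}]
Suppose $\Conf(M)$ is non-amenable. By theorem \ref{thm.main}, it is the isometry group of a metric in $[g]$. It has a compactly generated open subgroup which is non-amenable, hence of exponential growth. Frances proved \cite[Thm A]{frances.coarse} that if the isometry group of a closed, smooth Lorentzian $n$-manifold contains a closed, compactly generated subgroup of exponential growth, then it is virtually an extension, with compact kernel, of $\operatorname{PSL}_2(\RR)$ or of a discrete subgroup of $\operatorname{PO}(1,d)$ with $d\leq n-1$. This gives the first assertion.

These groups, like amenable groups, have the Haagerup property. Their closed subgroups with property $(T)$ are therefore compact, which gives the second assertion.
\end{proof}

\end{document}
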